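\documentclass[a4paper,12pt]{amsart}
\usepackage{amsthm,amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fin}{\mathrm{fin}}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
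\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ad}{ad}

\title[Mahler series in several variables]{On a hypertranscendence theorem for Mahler series in several variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Mahler equations, hypertranscendence, difference Galois groups, flat connections}
\subjclass[2020]{39A06, 12H05, 12H10, 11J91}

\begin{document}

\begin{abstract}
Let $T$ be a square matrix of non-negative integers, no eigenvalue of which is zero or a root of unity.
A power series in $n$ variables is $T$-Mahler if it solves a linear difference equation, with rational coefficients, for the monomial substitution defined by $T$.
When $n=1$, such a series is known to be either rational or hypertranscendental.
We prove this dichotomy for every $n$ and for equations of any order: a non-rational $T$-Mahler series is hypertranscendental in at least one variable.
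We also determine the matrices $T$ for which no non-rational $T$-Mahler series satisfies an algebraic partial differential equation.
\end{abstract}

\maketitle

\section*{Introduction}

Let $T$ be an $n\times n$ matrix with non-negative integer entries, whose eigenvalues are neither zero nor roots of unity.
It acts on formal power series in $x=(x_1,\dots,x_n)$ by the substitution $\sigma(x^m)=x^{Tm}$.
A series $f\in\C[[x]]$ is called $T$-Mahler if it satisfies an equation
\[
a_0f+a_1\,\sigma f+\cdots+a_s\,\sigma^sf=0,\qquad a_i\in\C(x),\quad a_s\neq0.
\]

The problem of finding the algebraic relations among the derivatives of such a series goes back to~\cite{Mah30}.
It comes from transcendence theory. The derivatives of a $T$-Mahler series are again $T$-Mahler, and Mahler's method, available in any number of variables by~\cite{AF20}, reduces questions on the values of these series to questions on the series themselves.

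For $n=1$ the problem is solved.
A Mahler series which satisfies a linear differential equation over $\C(x)$ is rational by~\cite{Bez94}; see also~\cite{SS19}.
Non-linear differential equations were excluded in~\cite{DHR18} when the difference Galois group is large.
Finally, it was proved in~\cite{ADH21} that every non-rational Mahler series is hypertranscendental, that is, it satisfies no algebraic differential equation.

For $n>1$, the results known to us deal with equations of the first order or with systems of a special shape, see~\cite{Mah30,LP77,Kub77,Nis96}.
Moreover, differential relations do occur. If $(u_j)$ is the Fibonacci sequence, the Mahler series
\[
f=\sum_{j\geq0}x_1^{u_{j+1}}x_2^{u_j}
\]
satisfies $(\theta_1^2-\theta_1\theta_2-\theta_2^2)^2f=f$, where $\theta_i=x_i\partial_{x_i}$.

In this paper we treat arbitrary $n$, $T$ and $s$.
Let $d\geq1$ be the smallest dimension of the Zariski closure of an orbit of $T$ in $\Q^n\setminus\{0\}$.
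We prove (Theorem~\ref{thm:main}) that \emph{if a $T$-Mahler series is not rational, then one can choose $d$ of the variables so that the series and all its derivatives in these variables are algebraically independent over $\C(x)$.}
In particular, a $T$-Mahler series which is differentially algebraic in each variable, for instance a holonomic one, is rational.

We deduce (Theorem~\ref{thm:all}) that \emph{no non-rational $T$-Mahler series satisfies an algebraic partial differential equation if and only if the characteristic polynomial of $T$ is irreducible over $\Q$ and its roots are multiplicatively independent.}

The proof rests on two statements about algebraic tori.
The first one says that a $\sigma$-invariant flat connection has neither singularities on the torus nor irregularity at infinity, even if it is only defined along an irrational foliation (\S\ref{se:conn}).
This extends to several variables the Mahler case of the classification in~\cite{SS19}.
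The second one is a summation criterion for rational functions (\S\ref{se:sum}).
They are combined by adding auxiliary variables and looking at the growth of the Galois groups of the resulting jet modules (\S\ref{se:jets}).

The plan of passing through the difference Galois group, so as to reach either a compatible connection or a summation problem, is that of~\cite{HS08,DHR18,ADH21}.
Our argument for simple groups is an infinitesimal form of a theorem of~\cite{Cas89}.
We only need the ordinary Galois theory of difference equations, and the case $n=1$ is not used.

\section{Notations}

We write exponents $m\in\Q^n\subset\C^n$ as columns, and linear forms on $\C^n$ as rows.
We set $\N=\Z_{\geq0}$.
The assumption on $T$ implies:
\begin{equation}\label{eq:finite}
\text{if $\Sigma\subset\C^n$ is finite and $\Sigma\subset T\Sigma$, then $\Sigma\subset\{0\}$.}
\end{equation}

For $m\in\Q^n$, let $Z_m\subset\C^n$ be the Zariski closure of $\{T^jm\colon j\in\N\}$. Set
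\[
d=\min\{\dim Z_m\colon m\in\Q^n\setminus\{0\}\}.
\]
Then $1\leq d\leq n$, and for an algebraic subset $Z\subset\C^n$ one has:
\begin{equation}\label{eq:small}
\text{if $TZ\subset Z$ and $\dim Z<d$, then $Z\cap\Q^n\subset\{0\}$.}
\end{equation}
Replacing $T$ by a power affects neither the assumption on $T$ nor the value of $d$.

Consider the fields
\[
K=\bigcup_{e\geq1}\C(x^{1/e})\ \subset\ L=\bigcup_{e\geq1}\Frac\C[[x^{1/e}]].
\]
The substitution $\sigma$ is an endomorphism of $L$ and an automorphism of $K$.

Let $A=\C[\xi_1,\dots,\xi_n]$ be the ring of polynomial functions on $\C^n$, and $A_{\leq k}$ the space of those of degree at most $k$.
Put $\theta_i=x_i\partial_{x_i}$, so that $P(\theta)x^m=P(m)x^m$ for $P\in A$.
For a linear form $v$, put $\theta_v=\sum v_i\theta_i$. One has
\begin{equation}\label{eq:rule}
\theta_v\,\sigma=\sigma\,\theta_{vT},\qquad P(\theta)\,\sigma=\sigma\,(P\circ T)(\theta).
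\end{equation}

By a \emph{level} we mean one of the fields $K_0=\C(x^{1/e})$.
It is the function field of a torus $X$, whose coordinate ring we denote by $R$.
On $K_0$, the map $\sigma$ is the pull-back by an isogeny $\varphi\colon X\to X$, which is finite and \'etale.
The local ring of a prime divisor $D\subset X$ is denoted by $\cO_D$.

If $V$ is a $\C$-vector space with an endomorphism $\sigma$, we denote by $V^\fin$ the union of its $\sigma$-stable subspaces of finite dimension over $\C$.

The next lemma is classical (cf.~\cite[Chapter~3]{Nis96}).

\begin{lemma}\label{lem:basic}
\begin{itemize}
\item[(i)] A hypersurface $Y\subset X$ with $\varphi^{-1}(Y)=Y$ is empty.
\item[(ii)] One has $L^\fin=\C$, and hence $K^\fin=\C$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $g\in R$ be a reduced equation of $Y$. As $\varphi$ is \'etale, $\sigma g$ is another one. So $\sigma g/g$ is a monomial, and $T$ permutes the differences of the exponents of $g$. By \eqref{eq:finite}, $g$ is a monomial.

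(ii) If not, there is $y\in L\setminus\C$ with $\sigma y=cy+c'$ for some constants $c\neq0$ and $c'$.
Let $w$ range over the real linear forms with positive, $\Q$-linearly independent entries. This set of forms is stable by $w\mapsto wT$.
For a non-zero series $g$, let $\nu_w(g)$ be the exponent of $g$ on which $w$ is minimal, and set $\nu_w(g/h)=\nu_w(g)-\nu_w(h)$. Then $\nu_w(\sigma z)=T\nu_{wT}(z)$.

Write $y=g/h$. The series $g-\gamma h$, for $\gamma\in\C$, have only finitely many Newton polyhedra, each with finitely many vertices. Hence the set $\Sigma$ of all $\nu_w(y-\gamma)$ is finite.
Since $y-\gamma=c^{-1}\sigma(y-c'-c\gamma)$, we have $\Sigma\subset T\Sigma$, so that $\Sigma=\{0\}$.
But if $\nu_w(y)=0$ and $\gamma$ is the leading coefficient of $y$, then $\nu_w(y-\gamma)\neq0$.
\end{proof}

\section{Review on difference Galois groups}

A \emph{$\sigma$-module} is a finite-dimensional $K$-vector space $N$ with a $\sigma$-semilinear bijection, also written $\sigma$.
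Let $\langle N\rangle$ be the category of $\sigma$-modules obtained from $N$ by direct sums, tensor products, duals and subquotients.

A \emph{$\sigma$-field} is an extension $\cE$ of $K$ with an automorphism extending $\sigma$.
We say that $\cE$ \emph{splits} $N$ if $\cE\otimes_KN$ has a $\sigma$-invariant basis.
Equivalently, the $\sigma$-equivariant maps span $\Hom_K(N,\cE)$ over $\cE$.
In this case $\cE$ splits every object of $\langle N\rangle$.
We put no condition on the invariants of $\sigma$ in $\cE$.

The invariants of $\sigma$ in $K$ are reduced to $\C$, so that \cite[Chapter~1]{PS97} gives:

\begin{theorem}\label{thm:PV}
Let $N$ be a $\sigma$-module.
\begin{itemize}
\item[(i)] There is a tensor equivalence $\omega$ from $\langle N\rangle$ to the category of finite-dimensional representations of a complex linear algebraic group $\Gal(N)$, which acts faithfully on $\omega(N)$.
\item[(ii)] If a $\sigma$-field $\cE$ splits $N$, then $\dim\Gal(N)\leq\trdeg_K\cE$.
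\end{itemize}
\end{theorem}

(For (ii), take a fundamental matrix $U$ with entries in $\cE$. The Picard-Vessiot ring of $N$ is a quotient of $K[U,1/\det U]$, and its spectrum is a torsor under $\Gal(N)$.)

Call a $\sigma$-module \emph{constant} if it is isomorphic to $K\otimes_\C V$, for $V$ a finite-dimensional $\C$-vector space with an automorphism.

\begin{lemma}\label{lem:const}
One has $(K\otimes V)^\fin=V$.
The functor $V\mapsto K\otimes V$ is fully faithful, and subquotients of constant modules are constant.
Thus $\Gal(K\otimes V)$ is the Zariski closure of the group generated by the automorphism of $V$.
\end{lemma}

\begin{proof}
The coordinates of an element of $(K\otimes V)^\fin$ in a basis of $V$ lie in $K^\fin=\C$. This gives the equality, and full faithfulness follows.
The composition factors of $K\otimes V$ are constant of rank one. Hence a simple submodule of $K\otimes V$ comes from a line in $V$. Dividing by it, one sees by induction on $\dim V$ that every submodule comes from a subspace of $V$.
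\end{proof}

\section{Invariant connections}\label{se:conn}

Let $W\subset\C^n$ be a $T$-stable subspace, and let $E=W^\perp$ be the space of linear forms vanishing on it.
An \emph{invariant connection along $E$} on a $\sigma$-module $N$ is a family of $\C$-linear maps $\nabla_v\colon N\to N$, depending linearly on $v\in E$, such that
\[
\nabla_v(au)=a\nabla_vu+(\theta_va)u,\qquad \nabla_v\,\sigma=\sigma\,\nabla_{vT}
\]
for $a\in K$ and $u\in N$. It is \emph{flat} if the $\nabla_v$ commute.

\begin{proposition}\label{pro:conn}
Assume that $W\cap\Q^n=\{0\}$. If $N$ has a flat invariant connection along $E$, then $N$ is constant.
\end{proposition}

\begin{proof}
Let $r$ be the rank of $N$. Fix a basis of $N$, and a level $K_0$ containing the entries of the matrices of $\sigma$ and of the $\nabla_v$. Let $N_0=K_0^r$ be the span of this basis.

\smallskip
(a) \emph{Singularities on $X$.}
Call a prime divisor $D\subset X$ good if $N_0$ contains an $\cO_D$-lattice stable by $\nabla$.
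Almost all divisors are good.
Suppose that $D=\varphi(D')$. If $\Lambda$ is a stable lattice at $D$, then $\cO_{D'}\,\sigma(\Lambda)$ is one at $D'$.
If $\Lambda'$ is a stable lattice at $D'$, then $\{u\in N_0\colon\sigma u\in\Lambda'\}$ is one at $D$, because $\ord_{D'}(\sigma a)=\ord_D(a)$.
So $D$ is good if and only if $D'$ is. By Lemma~\ref{lem:basic}~(i), all divisors are good.

Choose stable lattices $\Lambda_D$, equal to $\cO_D^r$ for almost all $D$. Their intersection $\Lambda$ is stable by $\nabla$, and for some non-zero $g\in R$ one has
\begin{equation}\label{eq:lattice}
gR^r\subset\Lambda\subset g^{-1}R^r.
\end{equation}

\smallskip
(b) \emph{Irregularity at infinity.}
A real linear form $w$ defines a non-archimedean absolute value on $K_0$, with
\[
\Bigl|\sum a_mx^m\Bigr|_w=\max\{\exp(wm)\colon a_m\neq0\}
\]
on $R$. It satisfies $|\theta_va|_w\leq|a|_w$ and $|\sigma a|_w=|a|_{wT}$.
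The weighted sup norms on $N_0$ given by the various bases are equivalent.
Let $\lambda_v(w)$ be the maximum of $1$ and of the spectral radius of $\nabla_v$ for these norms.

We compute $\lambda_v$ by the usual argument (cf.~\cite[\S11]{Kat70}).
For $v\neq0$, take a cyclic vector $u$ of $\nabla_v$, and write $\nabla_v^ru=\sum_{i<r}a_i\nabla_v^iu$. Then
\begin{equation}\label{eq:katz}
\lambda_v(w)=\max\bigl(1,\ \max_{i<r}|a_i|_w^{1/(r-i)}\bigr).
\end{equation}
Indeed, call $\mu$ the right hand side, and give the basis vector $\nabla_v^iu$ the weight $\mu^i$.
In this basis $\nabla_v=C+\theta_v$, where the companion matrix $C$ has norm at most $\mu$. Hence $\|\nabla_v\|\leq\mu$.
If $\mu>1$, then $C$ has an eigenvalue of absolute value $\mu$. So $\|C^k\|=\mu^k$, whereas $\|\nabla_v^k-C^k\|\leq\mu^{k-1}$.

Set $\lambda=\max_{v\in E}\lambda_v$. By flatness and the ultrametric inequality, it is enough to let $v$ run through a basis of $E$.
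By \eqref{eq:katz}, $\log\lambda$ is continuous and piecewise linear, with finitely many pieces, and it vanishes at $w=0$.

By the Leibniz rule, $\lambda_v(w)$ is the rate of growth in $k$ of the coordinates of the vectors $\nabla_v^iu_j$, $0\leq i\leq k$, for any basis $(u_j)$.
Comparing the bases $(u_j)$ and $(\sigma u_j)$, we get $\lambda_v(w)=\lambda_{vT}(wT)$. Thus $\lambda(w)=\lambda(wT)$.
Applying \eqref{eq:finite} to the set of gradients of $\log\lambda$, we find $\lambda\equiv1$.

\smallskip
(c) \emph{Local finiteness.}
The proof of \eqref{eq:katz} now shows that, for each $v$ and $w$, the powers of $\nabla_v$ are bounded.
Take $u\in\Lambda$, and let $\nabla^\alpha$ run through the monomials in the operators attached to a basis of $E$.
By \eqref{eq:lattice}, the coordinates of $g\nabla^\alpha u$ belong to $R$.
They are bounded for each $|\cdot|_w$, so that their exponents stay in a finite set.
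Hence the vectors $\nabla^\alpha u$ span a finite-dimensional space over $\C$.

\smallskip
(d) \emph{Conclusion.}
For $\mu\in E^*=\C^n/W$, let $V_\mu\subset N$ be the joint generalized eigenspace of the $\nabla_v$.
By (c), the direct sum $\bigoplus_\mu V_\mu$ spans $N$ over $K$.
By assumption $\Q^n$ embeds in $E^*$, and one has
\[
x^mV_\mu=V_{\mu+m},\qquad\sigma V_\mu\subset V_{T\mu}.
\]
Choose one $\mu$ in each class of $E^*/\Q^n$, and a $\C$-basis of each corresponding $V_\mu$.
These vectors form a basis of $\bigoplus_\mu V_\mu$ over $\C[x^m\colon m\in\Q^n]$, and hence a basis of $N$ over $K$.
So finitely many classes occur, and $T$ permutes them.
If $V_\mu\neq0$, it follows that $(T^e-1)\mu\in\Q^n$ for some $e\geq1$.
As $T^e-1$ is invertible both on $\Q^n$ and on $E^*$, we get $\mu\in\Q^n$.
Therefore $N=K\otimes V_0$.
\end{proof}

\begin{corollary}\label{cor:etale}
\begin{itemize}
\item[(i)] A finite \'etale $K$-algebra, with an automorphism extending $\sigma$, is a constant $\sigma$-module.
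\item[(ii)] For any $\sigma$-module $N$, the group $\Gal(N)$ becomes connected after replacing $\sigma$ by a suitable power.
\end{itemize}
\end{corollary}

\begin{proof}
(i) The derivations $\theta_v$ extend uniquely to the algebra. By uniqueness, they form a flat invariant connection with $W=0$.

(ii) Let $G_e$ be the Galois group of $(N,\sigma^e)$.
If $e$ divides $e'$, passing from $\sigma^e$ to $\sigma^{e'}$ is an exact tensor functor, which yields a closed embedding $G_{e'}\to G_e$.
By the descending chain condition, after replacing $\sigma$ by a power, all the embeddings $G_e\to G=G_1$ are isomorphisms.
The algebra of functions on $G/G^0$ corresponds to an algebra $B$ in $\langle N\rangle$. Its trace form is non-degenerate, so $B$ is \'etale.
By (i) and Lemma~\ref{lem:const}, $B=K\otimes V$ with $\sigma$ of finite order $e$ on $V$.
Then $G_e=G$ acts trivially on $\omega(B)$, which means that $G=G^0$.
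\end{proof}

\section{A summation criterion}\label{se:sum}

Let $P\in A$ have degree $k\geq1$, and let $P_k$ be its leading form.
We call $P$ \emph{anisotropic} if $P_k$ has no zero in $\Q^n\setminus\{0\}$.
For $g\in R$, write $\theta g=(\theta_1g,\dots,\theta_ng)$.

\begin{lemma}\label{lem:symbol}
Let $P$ be anisotropic of degree $k$.
\begin{itemize}
\item[(i)] Any non-zero prime ideal $\fp\subset R$ contains an element $g$ such that $P_k(\theta g)\notin\fp$.
\item[(ii)] The operator $P(\theta)$ is injective on any module over $R[\theta_1,\dots,\theta_n]$ which is a torsion $R$-module.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $\kappa=\Frac(R/\fp)$. After renumbering, $x_1,\dots,x_p$ is a transcendence basis of $\kappa$, with $p<n$.
Embed $\kappa$, over $\C(x_1,\dots,x_p)$, in the algebraically closed field of Hahn series with exponents in the lexicographically ordered group $\Q^p$.
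Let $m'\in\Q^p$ be the valuation of $x_n$.
In $\Omega_{\kappa/\C}$, write
\[
\dd x_n/x_n=\sum_{i\leq p}a_i\,\dd x_i/x_i.
\]
Differentiating the series $x_n$ term by term, one sees that $a_i$ lies in the valuation ring and has residue $m'_i$.
Hence $\eta=(-a_1,\dots,-a_p,0,\dots,0,1)$ reduces to a non-zero rational vector, and $P_k(\eta)\neq0$.
By the conormal exact sequence, $\eta$ is proportional over $\kappa$ to the class of $\theta g$ for some $g\in\fp$.

(ii) Let $u\neq0$ be an element of the module, and localize at a prime $\fp$ which is minimal over its annihilator.
Then $\fp\neq0$, and there is $j\geq0$ with $\fp^ju\neq0$ and $\fp^{j+1}u=0$.
By polarization, there is $g_1\in\fp$ with $g_1^ju\neq0$.
Adding to $g_1$ a general complex multiple of an element given by (i), we obtain $g\in\fp$ with $g^ju\neq0$ and $P_k(\theta g)\notin\fp$.
Now
\[
g^{j+k}P(\theta)u=\sum_i\binom{j+k}{i}(\ad g)^i\bigl(P(\theta)\bigr)\,g^{j+k-i}u.
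\]
The terms with $i>k$ vanish because $P(\theta)$ has order $k$, and those with $i<k$ because $g^{j+1}u=0$.
The remaining term is a non-zero integer times $P_k(\theta g)g^ju$, which is not zero.
\end{proof}

\begin{proposition}\label{pro:sum}
Let $b\in K$ and $c\in\C^\times$.
Let $I\subset A$ be an ideal with $I\circ T=I$, whose zero set has dimension less than $d$.
Assume that there is an $A$-linear map $\rho\colon I\to K/\C$ such that
\begin{equation}\label{eq:sum}
\sigma\rho(Q\circ T)-c\rho(Q)=Q(\theta)b\qquad\text{for all }Q\in I.
\end{equation}
Then $b\in\C+(\sigma-c)K$.
\end{proposition}

\begin{proof}
For any $s\in K$, the hypothesis is preserved by the change
\begin{equation}\label{eq:change}
b\mapsto b-(\sigma-c)s,\qquad\rho(Q)\mapsto\rho(Q)-Q(\theta)s.
\end{equation}
Since $I$ is finitely generated, $b$ and the values of $\rho$ belong to some level $K_0$.

Choose $k\geq1$ such that the finite-dimensional space $I_k=I\cap A_{\leq k}$ generates $I$, and its leading forms generate the ideal of leading forms of $I$.
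The zero set of the latter ideal is $T$-stable and has dimension less than $d$. By \eqref{eq:small}, it contains no non-zero rational vector.
Avoiding countably many hyperplanes in $I_k$, we find an anisotropic $P\in I_k$ of degree $k$.

\smallskip
(a) \emph{Removing the poles.}
Consider the module of principal parts
\[
\cB=\bigoplus_DK_0/\cO_D\ \supset\ K_0/R,
\]
where $D$ runs through the prime divisors of $X$.
The operators $\theta_i$ act on $\cB$. So does $\sigma$, by $(\sigma s)_D=\sigma(s_{\varphi(D)})$, and \eqref{eq:rule} holds.
For $s\in\cB$, let $\ord s\in\N$ be the largest order of a pole of $s$. Then $\ord\sigma s=\ord s$.

Let $g$ be a reduced equation of $D$. For $j\geq1$ and $a\in\cO_D$, the element $P(\theta)(ag^{-j})$ is equal, up to poles of lower order, to a non-zero integer times $aP_k(\theta g)g^{-j-k}$.
By Lemma~\ref{lem:symbol}~(i), $P_k(\theta g)$ is a unit of $\cO_D$. Hence
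\begin{equation}\label{eq:order}
\ord P(\theta)s=\ord s+k\qquad\text{for }s\neq0,
\end{equation}
and every element of $\cB$ is congruent modulo $P(\theta)\cB$ to one of order at most $k$.

Choose $s\in\cB$ such that $\rho(P)-P(\theta)s$ has order at most $k$.
Let $b'\in\cB$ and $\rho'\colon I\to\cB$ be the result of applying \eqref{eq:change} in $\cB$.
For $Q\in I_k$, the element $P(\theta)\rho'(Q)=Q(\theta)\rho'(P)$ has order at most $2k$. So $\ord\rho'(Q)\leq k$ by \eqref{eq:order}.
Then \eqref{eq:sum} gives $\ord P(\theta)b'\leq k$, so that $b'=0$.

It now follows from \eqref{eq:sum} that $\sigma$ maps the finite-dimensional space $\rho'(I_k)$ onto itself.
By Lemma~\ref{lem:basic}~(i), the union of the polar divisors of its elements is empty. So $\rho'=0$.
In particular, $P(\theta)s\in K_0/R$.
Applying Lemma~\ref{lem:symbol}~(ii) to $\cB/(K_0/R)$, we get $s\in K_0/R$.

Lifting $s$ to $K_0$, we may thus suppose that $b\in R$ and $\rho(I)\subset R/\C$.

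\smallskip
(b) \emph{Removing the monomials.}
Since $x^{Tm}\equiv cx^m$ modulo $(\sigma-c)R$, a further change \eqref{eq:change} with $s\in R$ ensures that $b$ has at most one exponent in each orbit of $T$.
Suppose that $x^m$, with $m\neq0$, has a non-zero coefficient $\beta$ in $b$.
For $j\in\Z$ and $Q\in I_k$, let $\rho_j(Q)$ be the coefficient of $x^{T^jm}$ in $\rho(Q)$.
The linear form $\rho_j$ vanishes for $|j|$ large, and \eqref{eq:sum} reads
\[
\rho_{j-1}(Q\circ T)-c\rho_j(Q)=
\begin{cases}
\beta\,Q(m)&\text{for }j=0,\\
0&\text{for }j\neq0.
\end{cases}
\]
The equations with $j\neq0$ force all the $\rho_j$ to vanish.
So $m$ is a zero of $I$, contradicting \eqref{eq:small}. Therefore $b\in\C$.
\end{proof}

\section{Jets and slow fields}\label{se:jets}

A \emph{$\sigma\theta$-field} is a $\sigma$-field with commuting derivations which extend the $\theta_i$ and satisfy \eqref{eq:rule}.
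We call such a field $\cE$ \emph{slow} if, for every finite subset $Y\subset\cE$,
\[
\trdeg_KK\bigl(P(\theta)y\colon y\in Y,\ P\in A_{\leq k}\bigr)=O(k^{d-1})\qquad\text{as }k\to\infty.
\]
It is enough to check this on finite subsets of a family which generates $\cE$ as a differential field over $K$.

The aim of this section is the following result.

\begin{theorem}\label{thm:slow}
A $\sigma$-module which is split by a slow $\sigma\theta$-field is constant.
\end{theorem}

Let $\cE$ be slow. For each invertible complex matrix $C$, adjoin to $\cE$ a matrix $U_C$ of indeterminates, with $\sigma U_C=CU_C$ and $\theta_iU_C=0$. The new field is again slow.
We therefore assume that $\cE$ splits all constant modules.
Let $\cT$ be the category of the $\sigma$-modules split by $\cE$.

Introduce new variables $t=(t_1,\dots,t_n)$, and set $S_k=\C[t]/(t)^{k+1}$.
Identify the span of the $t_i$ with $\C^n$ by $m\mapsto tm$, and let $\sigma$ act on the algebra $S_k$ through $T$.
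By \eqref{eq:rule}, the Taylor homomorphism
\[
\tau=\exp\Bigl(\sum t_i\theta_i\Bigr)\colon\cE\to\cE\otimes_\C S_k
\]
commutes with $\sigma$. The module of \emph{$k$-jets} of $N$ is
\[
J^kN=N\otimes_{K,\tau}(K\otimes S_k),
\]
regarded as a $\sigma$-module through $K=K\otimes1\subset K\otimes S_k$.

For a $T$-stable subspace $W\subset\C^n$, one has an exact sequence
\begin{equation}\label{eq:atiyah}
0\to N\otimes(\C^n/W)\to J^1N/(N\otimes W)\to N\to0.
\end{equation}
If $\iota$ is a section of it in the category of $\sigma$-modules, then $\nabla u=u\otimes1-\iota(u)$ defines an invariant connection along $W^\perp$.

\begin{lemma}\label{lem:jets}
If $N\in\cT$, then $J^kN\in\cT$ and
\[
\dim\Gal\bigl(J^kN\oplus(K\otimes S_k)\bigr)=O(k^{d-1}).
\]
\end{lemma}

\begin{proof}
Choose invariant bases of $\cE\otimes N$ and of $\cE\otimes\C^n$, and let $Y$ be the set of their coordinates.
The span of $Y$ over $K$ is $\sigma$-stable. Hence the derivatives of order at most $k$ of the elements of $Y$ generate a $\sigma$-field $\cE_k$, and $\cE_k$ splits $K\otimes S_k$.
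Applying $\tau$ to the coordinates of the first basis gives an invariant basis of $\cE_k\otimes J^kN$ over $\cE_k\otimes S_k$.
So $\cE_k$ splits $J^kN$ as well, and Theorem~\ref{thm:PV}~(ii) applies.
\end{proof}

\begin{lemma}\label{lem:ext}
An object of $\cT$ which is an extension of constant modules is constant.
\end{lemma}

\begin{proof}
We must show that $\Ext^1(V,V')\to\Ext^1_\cT(K\otimes V,K\otimes V')$ is onto, where $V$ and $V'$ are finite-dimensional $\C[\sigma^{\pm1}]$-modules.
In each variable, the source is right exact and the target is exact in the middle.
So we may take $V$ and $V'$ of dimension one.
After a twist, we are left with a module $M=K\oplus Ke$ in $\cT$, where
\[
\sigma e=ce+b,\qquad c\in\C^\times,\quad b\in K.
\]
It is enough to check the hypothesis of Proposition~\ref{pro:sum}.

Set $M_\infty=K\oplus(K\otimes A)$, and write $e_P$ for $1\otimes P$. Let $\sigma$ and $\theta_i$ act on $M_\infty$, semilinearly and by the Leibniz rule, with
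\[
\sigma e_{P\circ T}=ce_P+P(\theta)b,\qquad\theta_ie_P=e_{\xi_iP}.
\]
Then \eqref{eq:rule} holds, and $M_k=K\oplus(K\otimes A_{\leq k})$ is a $\sigma$-module.

As $\cE$ splits $M$, there is $y\in\cE$ with $\sigma y=cy+b$.
The map $M_k\to\cE$ given by $1\mapsto1$ and $e_P\mapsto P(\theta)y$ is equivariant.
Moreover, all the quotients $M_k/K$ lie in $\langle M_1/K\rangle$, so that they are split by one finitely generated $\sigma$-subfield of $\cE$.
By Theorem~\ref{thm:PV}~(ii), $\dim\Gal(M_k)=O(k^{d-1})$.

Let $U$ be the kernel of $\Gal(M_k)\to\Gal(M_k/K)$.
The map $g\mapsto g-1$ identifies $U$ with a linear subspace of $\Hom(\omega(M_k/K),\C)$.
So the vectors fixed by $U$ form a subrepresentation of $\omega(M_k)$ of codimension $\dim U$.
The corresponding submodule lies in $\langle M_k/K\rangle$, hence it is constant.
It follows that the image of
\[
M_k^\fin\to(M_k/K)^\fin=A_{\leq k}
\]
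has codimension $O(k^{d-1})$. The kernel of this map is $K^\fin=\C$.

Let $I\subset A$ be the image of $M_\infty^\fin$. For $P\in I$, define $\rho(P)\in K/\C$ by the condition $e_P-\rho(P)\in M_\infty^\fin$.
By \eqref{eq:rule}, $M_\infty^\fin$ is stable by the $\theta_i$. Hence $I$ is an ideal and $\rho$ is $A$-linear.
Stability by $\sigma$ gives $I\circ T=I$ and \eqref{eq:sum}.
Finally, the bound on the codimension shows that the zero set of $I$ has dimension less than $d$.
\end{proof}

\begin{lemma}\label{lem:one}
An object $N$ of $\cT$ of rank one is constant.
\end{lemma}

\begin{proof}
By Lemmas~\ref{lem:jets} and~\ref{lem:ext}, the module $J^1N\otimes N^*$ is constant.
It is an extension of $K$ by $K\otimes\C^n$, and $1$ is not an eigenvalue of $T$.
Hence \eqref{eq:atiyah} has a section for $W=0$, and $N$ has an invariant connection.
In a basis of $N$, write it as $\nabla_i=\theta_i+a_i$.
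The commutators $\theta_ia_j-\theta_ja_i$ span a $\sigma$-stable subspace of $K$ of finite dimension over $\C$, so they lie in $\C$.
Their expansions as iterated Laurent series have no constant term. Thus they vanish, and Proposition~\ref{pro:conn} applies.
\end{proof}

\begin{lemma}\label{lem:simple}
If $N\in\cT$ and $\Gal(N)$ is connected, then $\Gal(N)$ is solvable.
\end{lemma}

\begin{proof}
Otherwise, $\Gal(N)$ has a simple adjoint quotient, with Lie algebra $\fs$.
Let $M\in\langle N\rangle$ correspond to the representation $\fs$.
It is a simple $\sigma$-module of rank greater than one, so that $M^\fin=0$.
It is also a Lie algebra over $K$ with non-degenerate Killing form, so that $\Der_K(M)\simeq M$.

By Lemma~\ref{lem:jets}, we can fix $k\geq1$ such that $H=\Gal(J^kM\oplus(K\otimes S_k))$ satisfies
\begin{equation}\label{eq:dimH}
\dim H<\binom{k+d}{d}.
\end{equation}
By Lemma~\ref{lem:const}, $H$ acts on $\omega(K\otimes S_k)=S_k$ through the Zariski closure of the powers of $T$, which is commutative.
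Let $\fh$ be the Lie algebra of the kernel of this action.

The space $\fl=\omega(J^kM)$ is a Lie algebra over $S_k$, and $\gr\fl=\fs\otimes S_k$ for the $t$-adic filtration.
By induction along this filtration, $\ad$ identifies $\fl$ with its algebra of $S_k$-linear derivations.
Thus $\fh$ is an $H$-stable complex Lie subalgebra of $\fl$.

As $\fh$ contains the derived algebra of the Lie algebra of $H$, we have $\gr_0\fh=\fs$.
Then $\gr_1\fh$ is an $\fs$-submodule of $\fs\otimes\C^n$. So $\gr_1\fh=\fs\otimes W$ for a subspace $W$, which is stable by $H$ and hence by $T$.
Since $[\fs,\fs]=\fs$, taking brackets gives
\[
\gr_j\fh\supset\fs\otimes\operatorname{Sym}^jW\qquad\text{for }0\leq j\leq k.
\]
Comparing with \eqref{eq:dimH}, we get $\dim W<d$. By \eqref{eq:small}, $W\cap\Q^n=\{0\}$.

The image of $\fh$ in $\omega(J^1M/(M\otimes W))$ is an $H$-stable Lie subalgebra which maps isomorphically onto $\fs$.
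Hence the sequence \eqref{eq:atiyah} for $M$ has a section compatible with $\sigma$ and with brackets.
We obtain an invariant connection along $W^\perp$, whose operators are derivations of the Lie algebra $M$.
Their commutators lie in $\Der_K(M)^\fin\simeq M^\fin=0$.
By Proposition~\ref{pro:conn}, $M$ is constant. This contradicts $M^\fin=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:slow}]
By Lemma~\ref{lem:const}, a module $N$ is constant if and only if $N^\fin$ spans it. This condition is unchanged when $\sigma$ is replaced by a power.
By Corollary~\ref{cor:etale}~(ii), we may therefore take $\Gal(N)$ connected.
By Lemma~\ref{lem:simple} and the Lie-Kolchin theorem, the composition factors of $N$ have rank one.
They are constant by Lemma~\ref{lem:one}, and then so is $N$ by Lemma~\ref{lem:ext}.
\end{proof}

\section{Hypertranscendence theorem}\label{se:main}

For $J\subset\{1,\dots,n\}$, let $\N^J\subset\N^n$ be the set of multi-indices supported by $J$.

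\begin{theorem}\label{thm:main}
Let $f\in\C[[x]]$ be a $T$-Mahler series which is not rational.
Then there is a subset $J\subset\{1,\dots,n\}$ with $d$ elements, such that the series $\partial^\alpha f$, for $\alpha\in\N^J$, are algebraically independent over $\C(x)$.
\end{theorem}

\begin{proof}
Suppose that there is no such subset. We will show that $f$ is rational.

Let $N\subset L$ be the span over $K$ of the series $\sigma^jf$. It is a $\sigma$-module, of rank $r$, say.
Let $F_k\subset L$ be the field generated over $K$ by the $P(\theta)u$, for $u\in N$ and $P\in A_{\leq k}$.
Each $F_k$ is a finitely generated $\sigma$-field, and $F=\bigcup_kF_k$ is a $\sigma\theta$-field.

\smallskip
(a) \emph{The field $F$ is slow.}
The $\theta_i$ act on $\Omega_{F/K}$, and commute with $\dd$.
The transcendence degree $\delta(k)$ of $K(\theta^\alpha f\colon|\alpha|\leq k)$ over $K$ is the dimension of the $F$-span of the $\theta^\alpha\dd f$, for $|\alpha|\leq k$.
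These spans form a filtration, whose graded module is $F[\xi]/\mathfrak a$ for a homogeneous ideal $\mathfrak a$.
For each $J$ with $d$ elements, the forms $\theta^\alpha\dd f$ with $\alpha\in\N^J$ are linearly dependent. Hence $\mathfrak a$ contains a non-zero polynomial in the $\xi_i$ with $i\in J$.
So $F[\xi]/\mathfrak a$ has Krull dimension less than $d$, and $\delta(k)=O(k^{d-1})$.
By \eqref{eq:rule}, the same bound holds for each $\sigma^jf$.

\smallskip
(b) \emph{The field $K$ is algebraically closed in $F$.}
Its algebraic closure in $F_k$ is a finite $\sigma$-stable extension.
By Corollary~\ref{cor:etale}~(i), this extension is spanned over $K$ by elements of $L^\fin=\C$.

\smallskip
(c) \emph{A slow field splits $N$.}
By (b), the tensor product over $K$ of $r$ copies of $F$ is a domain.
Its fraction field $\cE$ is a $\sigma\theta$-field, which is slow by (a).
The factors give $r$ equivariant maps $N\to\cE$. In a basis $u_1,\dots,u_r$ of $N$, their determinant is
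\[
\sum_{\pi\in\mathfrak S_r}\operatorname{sgn}(\pi)\,u_{\pi(1)}\otimes\cdots\otimes u_{\pi(r)}\neq0.
\]

\smallskip
By Theorem~\ref{thm:slow}, $N$ is spanned by $N^\fin\subset L^\fin=\C$. Hence $f\in\C(x^{1/e})$ for some $e$.
As the exponents of $f$ are integers, $f$ is fixed by the Galois group of this field over $\C(x)$.
\end{proof}

Since $d\geq1$, we obtain:

\begin{corollary}
Let $f$ be a $T$-Mahler series. Assume that, for each $i$, it satisfies a non-trivial algebraic differential equation in the variable $x_i$, with coefficients in $\C(x)$. Then $f$ is rational.
In particular, a holonomic $T$-Mahler series is rational.
\end{corollary}

\section{Lacunary series}\label{se:lacunary}

The simplest Mahler series account for the integer $d$.
For $m\in\N^n\setminus\{0\}$, set
\[
f_m=\sum_{j\geq0}x^{T^jm}.
\]
It satisfies $\sigma f_m=f_m-x^m$, so it is $T$-Mahler.
It is not rational. Otherwise, Lemma~\ref{lem:basic}~(i) would apply to its polar divisor, and $f_m$ would be a Laurent polynomial.

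One has $P(\theta)f_m=0$ for every $P\in A$ which vanishes on $Z_m$.
If $J$ has more than $\dim Z_m$ elements, there is such a $P\neq0$ involving only the $\xi_i$ with $i\in J$.
Thus Theorem~\ref{thm:main} is optimal whenever the minimum defining $d$ is attained on $\N^n$.

\begin{theorem}\label{thm:all}
The following conditions are equivalent.
\begin{itemize}
\item[(i)] For every non-rational $T$-Mahler series $f$, all the derivatives $\partial^\alpha f$, $\alpha\in\N^n$, are algebraically independent over $\C(x)$.
\item[(ii)] The characteristic polynomial of $T$ is irreducible over $\Q$, and its roots are multiplicatively independent.
\end{itemize}
\end{theorem}

\begin{proof}
Suppose first that the characteristic polynomial is irreducible.
Then $T$ is diagonalizable, and a non-zero rational vector $m$ has non-zero coordinates in a basis of eigenvectors.
Hence $\dim Z_m$ is the rank of the multiplicative group generated by the eigenvalues.
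If this rank is $n$, then $d=n$, and (i) is Theorem~\ref{thm:main}.
If it is smaller, the series $f_m$ show that (i) fails.

Suppose now that the characteristic polynomial is reducible.
By the Perron-Frobenius theorem, $T$ has an eigenvector with non-negative entries.
Let $\chi\in\Q[z]$ be the minimal polynomial of its eigenvalue.
The rational polyhedral cone $\ker\chi(T)\cap\R_{\geq0}^n$ is not reduced to $0$, so it contains some $m\in\N^n\setminus\{0\}$.
Then $\dim Z_m\leq\deg\chi<n$, and $f_m$ shows again that (i) fails.
\end{proof}

\begin{example}
Consider the matrices
\[
T_1=\begin{pmatrix}1&1\\1&0\end{pmatrix},\qquad T_2=\begin{pmatrix}1&3\\1&0\end{pmatrix}.
\]
The eigenvalues of $T_1$ have product $-1$, so $d=1$. The series $f_m$, for $m$ the first basis vector, is the one in the Introduction.

The eigenvalues $(1\pm\sqrt{13})/2$ of $T_2$ generate the two prime ideals above $3$ in the ring of integers of $\Q(\sqrt{13})$. They are thus multiplicatively independent, and $d=2$.
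Hence a power series which satisfies both a linear equation over $\C(x_1,x_2)$ for the substitution $(x_1,x_2)\mapsto(x_1x_2,\,x_1^3)$ and a single non-trivial algebraic partial differential equation is rational.
\end{example}

\end{document}
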